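\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eqd}{\overset{d}{=}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arccot}{arccot}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Tracy--Widom laws for sums of random matrices with arbitrary $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $\beta>0$, two spectra can be added by multiplying their spherical
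functions. For $\beta=1,2,4$ this gives the spectrum of $A+UBU^*$ with a Haar
distributed $U$. We prove edge universality for this operation, for all
$\beta>0$ and for general deterministic summands. At a regular edge of the
free convolution, the outermost eigenvalue has the Tracy--Widom law with
parameter $\beta$ as its limit, and each following eigenvalue converges in law
to the corresponding point of the Airy$_\beta$ process. A critical spike leads
to the laws of Bloemendal and Vir\'ag. The proof rests on a M\"obius
invariance of the eigenvalue counting function. It yields an exact Markov
chain that replaces the missing tridiagonal model.
\end{abstract}

\section{Introduction}

Kuijlaars and Rom\'an \cite{KR} studied sums of unitarily invariant Hermitian
matrices through the spherical transform, which turns a sum into a product.
Their computations depend on the Harish-Chandra/Itzykson-Zuber determinant
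and so are confined to $\beta=2$. The product rule itself makes sense for
every $\beta>0$, and it serves as the definition of $\beta$-addition, see
\cite{GM,BCG}.

A basic question is whether $\beta$-sums have the same edge fluctuations as
the Gaussian $\beta$-ensemble. For matrices this was proved, under various
regularity assumptions, by Ahn \cite{Ahn} for $\beta=2$ and by Ji and Park
\cite{JP} for $\beta=1,2$. For general $\beta$, Keating and Xu \cite{KX}
treated sums of Gaussian and Laguerre ensembles, see also \cite{GXZ}. The case
of one Gaussian summand and $\beta\ge1$ is Dyson Brownian motion \cite{AH}.
For two deterministic spectra and general $\beta$ no matrix model is known.
It is not even known that the sum is a probability measure \cite{Ros,RV}, so
that methods such as loop equations \cite{BH} do not apply directly.
The aim of this paper is to prove the Tracy--Widom law in this generality.

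Fix $\beta>0$ and put
\[ dm(x)=|\Delta_n(x)|^\beta\,dx,\qquad \Delta_n(x)=\prod_{j<k}(x_k-x_j). \]
Let $\varphi_s(x)$, $s,x\in\R^n$, be the multivariate Bessel function. For
$\beta=1,2,4$ it is the spherical function $\int e^{i\Tr(SUXU^*)}dU$. The
spherical transform and the convolution of symmetric Schwartz functions are
defined by
\begin{equation}\label{eq:transform}
 \widehat f(s)=\int f(x)\varphi_s(-x)\,dm(x),\qquad
 \widehat{f*g}=\widehat f\cdot\widehat g .
\end{equation}
The $\beta$-sum of $a,b\in\R^n$ is the distribution with transform
$\varphi_s(-a)\varphi_s(-b)$. The next proposition gives a meaning to its
$j$th eigenvalue without assuming positivity. We write $c_{(j)}$ for the
$j$th largest entry of $c$.

\begin{proposition}\label{prop:law}
For $1\le j\le n$ and $a,b\in\R^n$ there is a real random variable
$\lambda_j(a,b)$, with a law that is symmetric in the entries of $a$ and of
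$b$ and weakly continuous in $(a,b)$, such that
\begin{equation}\label{eq:law}
 \int F(c_{(j)})\,(f*g)(c)\,dm(c)
 =\iint \E F(\lambda_j(a,b))\,f(a)g(b)\,dm(a)\,dm(b)
\end{equation}
for all symmetric Schwartz functions $f,g$ and bounded continuous $F$.
These properties determine the law. Whenever the $\beta$-sum of $a$ and $b$
is a finite measure, and in particular for $\beta=1,2,4$, this law is its
$j$th marginal.
\end{proposition}

Now let $a,b\in\R^n$ depend on $n$, and put
$G_a(\omega)=\frac1n\sum_i(\omega-a_i)^{-1}$. Suppose that $\omega_1,\omega_2$
are real numbers with $G_a(\omega_1)=G_b(\omega_2)=u\ne0$. Using the local
inverses at these points we define, for $v$ near $u$,
\[ K(v)=G_a^{-1}(v)+G_b^{-1}(v)-\frac1v . \]
We call $E=K(u)$ a \emph{regular right edge} if there is $c>0$, independent
of $n$, with
\begin{equation}\label{eq:regular}
 K'(u)=0,\quad K''(u)\ge c,\quad |u|\ge c,\quad
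 |\omega_1-a_i|\ge c,\quad|\omega_2-b_i|\ge c\quad\text{for all }i .
\end{equation}
This describes a square root edge of the free convolution of the two
empirical measures, with subordination points $\omega_1,\omega_2$ outside the
spectra. It may be the edge of an interior gap. We put
\begin{equation}\label{eq:constants}
 \gamma=\Big(\frac{K''(u)}2\Big)^{1/3},\qquad
 n_0=\#\{a_i>\omega_1\}+\#\{b_i>\omega_2\}-n\one_{u<0}.
\end{equation}

The limit laws are described by the Riccati diffusion
\begin{equation}\label{eq:riccati}
 dq=(\zeta+t-q^2)\,dt+\frac2{\sqrt\beta}\,dB_t,\qquad
 q(0)=\tau\in(-\infty,\infty],
\end{equation}
which restarts from $+\infty$ after each explosion to $-\infty$. The number
$\cE(\zeta,\tau)$ of explosions is almost surely finite. By Ram\'irez, Rider
and Vir\'ag \cite{RRV}, $\zeta\mapsto\P(\cE(\zeta,\infty)<j)$ is the
distribution function of the $j$th point of the Airy$_\beta$ process, and
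$j=1$ gives the Tracy--Widom law $\mathrm{TW}_\beta$. Finite values of $\tau$
give the spiked laws of Bloemendal and Vir\'ag \cite{BV}.

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $\beta>0$ and let $E$ be a regular right edge.
\begin{enumerate}
\item[\rm(a)] For every $j\ge1$ and $\zeta\in\R$,
\begin{equation}\label{eq:main}
 \lim_{n\to\infty}\P\Big(\lambda_{n_0+j}(a,b)\le E+\gamma n^{-2/3}\zeta\Big)
 =\P(\cE(\zeta,\infty)<j).
\end{equation}
In particular $\gamma^{-1}n^{2/3}(\lambda_{n_0+1}-E)$ converges in law to
$\mathrm{TW}_\beta$.
\item[\rm(b)] Suppose instead that $a$ has one exceptional entry $a_*$, that
$G_a$, \eqref{eq:regular} and \eqref{eq:constants} refer to its other $n-1$
entries, and that
\[ \gamma\,|G_a'(\omega_1)|\,n^{1/3}(\omega_1-a_*)\to\tau\in\R. \]
Then \eqref{eq:main} holds with $\cE(\zeta,\tau)$ on the right.
\end{enumerate}
\end{theorem}

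Left edges follow by reflection. At the top of the spectrum we have $n_0=0$,
and \eqref{eq:regular} holds under mild conditions on the limiting spectra,
see Corollary \ref{cor:top}.

Section 2 shows that the number of positive eigenvalues of a
$\beta$-difference is M\"obius invariant, up to an explicit shift. As a
consequence one step of Gaussian elimination, along an eigenvector of either
summand, has an exact analogue for every $\beta$. This also gives Proposition
\ref{prop:law}. Section 3 contains the proof of Theorem \ref{thm:main}. Each
elimination creates an outlier in the other summand, and we eliminate that
outlier next. The resulting chain is a random version of the fixed point
iteration for subordination functions \cite{BB}, run backwards, and it
converges to \eqref{eq:riccati}. Counting eigenvalues by explosions of a
Riccati equation is the idea of \cite{RRV}. Section 4 treats special cases.

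\begin{remark}
Theorem \ref{thm:main} is about one eigenvalue at a time. We do not prove
joint convergence of several eigenvalues, and the positivity of their joint
distribution remains open.
\end{remark}

\section{Spherical functions and eigenvalue counts}

\subsection{Known facts}

The Dunkl operators are
\[ T_i=\partial_i+\frac\beta2\sum_{k\ne i}\frac{1-s_{ik}}{x_i-x_k}, \]
where $s_{ik}$ exchanges $x_i$ and $x_k$. They commute, and
$T_i(fg)=(\partial_if)g+fT_ig$ if $f$ is symmetric. The Dunkl transform
extends \eqref{eq:transform} to functions that are not symmetric. It is a
bijection of the Schwartz space and a multiple of an isometry of $L^2(m)$,
and it is injective on finite measures. It turns $T_j$ into multiplication by
$is_j$, and multiplication by $x_j$ into $iT_j$. Also $|\varphi_s|\le1$.
See \cite{Ros2} for these facts.

Let $\mathcal D$ be the space of smooth symmetric functions with compact
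support. For $g\in\mathcal D$ let $\delta_a*g$ be the function with transform
$\varphi_s(-a)\widehat g(s)$. Write $J_b(y)=\varphi_{-iy}(b)$, an entire
function of $y$. The symmetry of the pairing $(P,Q)\mapsto(P(T)Q)(0)$ shows
that, for symmetric polynomials $Q$,
\begin{equation}\label{eq:moments}
 \int Q\,(\delta_a*g)\,dm=\int\big(J_b(T)Q\big)(a)\,g(b)\,dm(b).
\end{equation}

Throughout, $w=(w_1,\dots,w_n)$ denotes a Dirichlet random vector with all
parameters equal to $\beta/2$. The \emph{corner} of $b$ is the random vector
$b^\circ$ of the $n-1$ zeros of $\sum_jw_j/(t-b_j)$. We need three further
results.
\begin{enumerate}
\item[(F1)] $J_b(0,y_2,\dots,y_n)=\E J_{b^\circ}(y_2,\dots,y_n)$. This is the
branching rule of \cite{OO,GK}, combined with the Dixon--Anderson density
\cite[Chapter 4]{For}.
\item[(F2)] If $g$ is supported in the ball $B(0,r)$, then $\delta_a*g$ is
supported within distance $r$ of the permutations of $a$
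\cite[Theorem 1.7]{DH}.
\item[(F3)] $\int|\varphi_s(a)|^2e^{-t|s|^2}dm(s)\le C/m(B(a,\sqrt t))$, by
the heat kernel bound of \cite[Section 4]{ADH}.
\end{enumerate}

Let $O_j\subset\R^n$ be the set of vectors with exactly $j$ positive entries,
and let $\check g(x)=g(-x)$. For $f,g\in\mathcal D$ we define
\begin{equation}\label{eq:Phi}
 \Phi_j(a,g)=\int_{O_j}\delta_a*\check g\,dm,\qquad
 \Phi_j(f,g)=\int_{O_j}f*\check g\,dm .
\end{equation}
The first is continuous in $a$, and the second is its integral against
$f\,dm$. For matrices these are probabilities that a difference $A-B$ has $j$
positive eigenvalues.

\subsection{M\"obius invariance}

Let $M_t(x)=x/(1-tx)$ act on each entry of a vector. For $f\in\mathcal D$ let
$f_t\,dm$ be the image of $f\,dm$ under $M_t$. Then $f_t\in\mathcal D$ as long
as $1-tx_i>0$ on the support of $f$, and we only consider such $t$.

\begin{lemma}\label{lem:flow}
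$\Phi_j(f_t,g_t)$ and $\Phi_j(M_ta,g_t)$ do not depend on $t$.
\end{lemma}

\begin{proof}
If a vector field $k=(k_1,\dots,k_n)$ is equivariant under permutations, then
\begin{equation}\label{eq:div}
 \sum_lT_lk_l=|\Delta_n|^{-\beta}\operatorname{div}\big(|\Delta_n|^\beta k\big).
\end{equation}
Hence $\partial_tf_t=-Vf_t$ with $Vf=\sum_lT_l(x_l^2f)$, and the reflected
function $\check g_t$ satisfies the same equation with the opposite sign. For
any $f,g\in\mathcal D$ the transform of $Vf*g-f*Vg$ is
\[ -i\sum_ls_l\big(\widehat g\,T_l^2\widehat f-\widehat f\,T_l^2\widehat g\big)
 =-i\sum_ls_lT_l\big(\widehat g\,\partial_l\widehat f
 -\widehat f\,\partial_l\widehat g\big). \]
Therefore $Vf*g-f*Vg=\sum_lT_l(x_lk_l)$ for an equivariant Schwartz field
$k$. The field $(x_lk_l)_l$ is tangent to the coordinate hyperplanes. By
\eqref{eq:div} and the divergence theorem, the integral of this function over
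$O_j$ with respect to $m$ is zero. This proves the first claim, and the
second follows by letting $f\,dm$ concentrate at $a$.
\end{proof}

\subsection{An eigenvalue at infinity}

For $g\in\mathcal D$ let $g^\circ\,dm$ be the measure on $\R^{n-1}$ obtained
from $g\,dm$ by taking corners. By (F1) its transform is
$\widehat g(0,\cdot)$, so $g^\circ$ is again smooth with compact support.

\begin{lemma}\label{lem:infinity}
Let $a=(a_1,a')$ with $a_1\to+\infty$ and $a'\to a'_\infty$, and let
$g\to g_\infty$ in $\mathcal D$. Then
$\Phi_j(a,g)\to\Phi_{j-1}(a'_\infty,g_\infty^\circ)$.
\end{lemma}

\begin{proof}
Put $A=a_1^{\beta(n-1)}$. There is $L$ such that
$m(B(a,\sqrt t))\ge c\,t^LA$ for $t\le1$. Moreover
$|\widehat g(s)|^2\le C\int_0^1t^Le^{-t|s|^2}dt$. So (F3) and the Plancherel
formula give
\[ \int|\delta_a*\check g|^2\,dm\le C/A. \]
By (F2), on the support of $\delta_a*\check g$ one entry is $a_1+O(1)$ and
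the others are bounded. Let $\nu$ be the image of $(\delta_a*\check g)\,dm$
when the large entry is dropped. On the support $|\Delta_n|^\beta$ is
comparable to $A|\Delta_{n-1}|^\beta$. By the Cauchy--Schwarz inequality the
measures $\nu$ thus have densities that are bounded in $L^2(m)$, and their
supports lie in a fixed compact set. It therefore suffices to identify the
limits of their moments.

Let $P$ be a symmetric polynomial in $x_2,\dots,x_n$. For large $k$ there is a
symmetric polynomial $Q$ in $n$ variables, of degree $k$ in each, in which
$x_1^k$ has coefficient $P$. Then
\[ \int P\,d\nu=a_1^{-k}\int Q\,(\delta_a*\check g)\,dm+O(1/a_1). \]
The Dunkl operators preserve the polynomials of degree at most $k$ in each
variable. On this space $\partial_1$ and the divided differences that involve
$x_1$ have images of degree less than $k$ in $x_1$. So on the coefficient of
$x_1^k$, the operator $T_1$ acts as zero and $T_2,\dots,T_n$ act as the Dunkl
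operators $T'$ in $n-1$ variables. By \eqref{eq:moments},
\[ \int P\,d\nu\to\int\big(J_{-b}(0,T')P\big)(a'_\infty)\,g_\infty(b)\,dm(b). \]
By (F1) and \eqref{eq:moments} these are the moments of
$\delta_{a'_\infty}*\check g^\circ_\infty$.
\end{proof}

\subsection{The recursion}

Let $b$ have distinct entries and put $m_d=\sum_jw_jb_j^d$. Then
\begin{equation}\label{eq:H}
 H(t)=t-\Big(\sum_j\frac{w_j}{t-b_j}\Big)^{-1}
 =m_1+\sum_{l=1}^{n-1}\frac{r_l}{t-b_l^\circ},\qquad r_l>0 .
\end{equation}
For a number $p$ that is not an entry of $b$, the \emph{$p$-corner} of $b$ is
the random vector $b'$ of the $n-1$ solutions of $H(t)=p$. Equivalently,
\begin{equation}\label{eq:polar}
 \sum_jw_j\frac{b_j-p}{t-b_j}=0 .
\end{equation}
Equation \eqref{eq:polar} is preserved when a M\"obius map is applied to $t$,
$p$ and $b$, and for $p=\infty$ it defines the ordinary corner. The $b_j$ cut
the projective line into $n$ arcs. Each arc that does not contain $p$
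contains one solution. By \eqref{eq:H} there is a solution to the right of
all $b_l^\circ$ exactly when $p>m_1$. It follows that
\begin{equation}\label{eq:count}
 \one_{p>m_1}=1+\#\{b'_j>p\}-\#\{b_j>p\}.
\end{equation}

We call $(a,b)$ \emph{generic} if its $2n$ entries are distinct.

\begin{theorem}\label{thm:recursion}
For generic $(a,b)$ there is a random variable $\cN(a,b)\in\{0,\dots,n\}$,
with a law that is continuous in $(a,b)$, such that
\begin{equation}\label{eq:kernel}
 \Phi_j(f,g)=\iint\P(\cN(a,b)=j)\,f(a)g(b)\,dm(a)\,dm(b).
\end{equation}
It has the following properties.
\begin{enumerate}
\item[\rm(a)] $\cN(a,b)\eqd n-\cN(b,a)\eqd n-\cN(-a,-b)$.
\item[\rm(b)] If $M\in\mathrm{SL}(2,\R)$ has its pole at
$e\in\R\cup\{\infty\}$, and $e$ is not an entry of $a$ or $b$, then
\[ \cN(Ma,Mb)\eqd\cN(a,b)-\#\{a_i>e\}+\#\{b_i>e\}. \]
\item[\rm(c)] Let $p$ be any entry of $a$, let $a'$ consist of the other
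entries, and let $b'$ be the $p$-corner of $b$. Then
\begin{equation}\label{eq:recursion}
 \cN(a,b)\eqd\one_{p>m_1}+\cN(a',b'),
\end{equation}
where $\cN(a',b')$ is sampled conditionally on $w$.
\end{enumerate}
\end{theorem}

For matrices, $p-m_1$ is a diagonal entry of $A-B$, and \eqref{eq:recursion}
is the additivity of inertia under Schur complements.

\begin{proof}
For $n=1$ take $\cN=\one_{a>b}$. Assume the theorem for $n-1$. For an entry
$p$ of $a$, let $R_p(a,b)$ be the right-hand side of \eqref{eq:recursion}.
For an entry $p$ of $b$, put $R_p(a,b)=n-R_p(b,a)$. Since $(a',b')$ is almost
surely generic, these $2n$ laws are well defined and continuous.

Let $p$ be an entry of $a$, and let $L\in\mathrm{SL}(2,\R)$ have its pole at
$p$. By \eqref{eq:count} and part (b) for $n-1$,
\begin{equation}\label{eq:Rp}
 R_p(a,b)\eqd1+\#\{a_i>p\}-\#\{b_i>p\}+\cN\big(La',(Lb)^\circ\big).
\end{equation}
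If we replace $a,b,p,L$ by $Ma,Mb,Mp,LM^{-1}$, the last term does not change.
Since $\one_{Mt>Mp}=\one_{t>p}-\one_{t>e}+\one_{p>e}$, every $R_p$ obeys the
rule (b).

For $a$ and the support of $g$ in a fixed ball, (F2) and the Plancherel
formula give $|\Phi_j(a,g)|\le C\|g\|_{L^2(m)}$. So the form $\Phi_j(f,g)$ has
a locally square integrable kernel $\phi_j(a,b)$, and it suffices to find this
kernel at generic points.

Suppose that the largest of all $2n$ entries is $p=a_1$. A common translation
of $a$ and $b$ changes nothing, so we assume $p>0$. Let $g$ be supported close
to the permutations of $b$. We let $t\uparrow1/p$ in Lemma \ref{lem:flow} and
apply Lemma \ref{lem:infinity}. With \eqref{eq:Rp} for $L=M_{1/p}$ and the
induction hypothesis, we obtain
\[ \phi_j(a,b)=\P(R_p(a,b)=j) \]
almost everywhere in this region. By \eqref{eq:Phi} we have
$\phi_j(a,b)=\phi_{n-j}(b,a)=\phi_{n-j}(-a,-b)$, and the $R_p$ transform in the
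same way. Hence the formula holds whenever $p$ is the largest or the smallest
of the $2n$ entries.

By continuity, the laws of $R_p$ for the largest and the smallest entry agree
at every generic point. Any two neighbouring entries become the largest and
the smallest under a M\"obius map with its pole between them. Since each
$R_p$ obeys (b), all $2n$ laws coincide. This common law has the required
properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:law}}

We claim that $\cN(a,b)$ is stochastically increasing in each $a_i$, and hence
decreasing in each $b_i$. We use induction and compare \eqref{eq:recursion}
for $p<\tilde p$ with the same $w$. The function $H$ decreases between its
poles. If $p$ and $\tilde p$ lie on the same side of $m_1$, all entries of
$b'$ decrease, and we are done. If $p<m_1<\tilde p$, the indicator increases by
one, one entry of $b'$ moves from the far left to the far right, and the other
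entries decrease. That one entry lowers $\cN$ stochastically by at most one.
Indeed, by induction we may place it at $-R$ and $R$ and let $R\to\infty$.
When we eliminate it by Theorem \ref{thm:recursion}, both corners tend to the
ordinary corner and only the indicators differ. This proves the claim.

For generic $(a,z-b)$ we now define
\begin{equation}\label{eq:deflambda}
 \P(\lambda_j(a,b)\le z)=\P\big(\cN(a,z-b)<j\big).
\end{equation}
This is increasing in $z$. By \eqref{eq:recursion} it equals $0$ for very
negative $z$ and $1$ for very large $z$. Monotonicity and translation
invariance show that changing the entries of $a$ by at most $\varepsilon$ moves
each quantile by at most $\varepsilon$, and the same holds for $b$. So the law
extends continuously to all $(a,b)$. Formula \eqref{eq:law} follows from
\eqref{eq:kernel} for $f,g\in\mathcal D$, and then by density. Uniqueness is
clear.

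For the last statement let $p_t(a,\cdot)$ be the heat kernel, with transform
$e^{-t|s|^2}\varphi_s(-a)$. It is a Schwartz probability density that
concentrates at the permutations of $a$ as $t\to0$ \cite{Ros2}. If the
$\beta$-sum is a finite measure $\mu$, then
$p_t(a,\cdot)*p_t(b,\cdot)=\int p_{2t}(c,\cdot)\,d\mu(c)$, and we let $t\to0$
in \eqref{eq:law}. \qed

\section{The edge limit}

\subsection{A normal form}

We write $\av{x^d}$ for the average of the $d$th powers of the entries of $x$,
and $\|x\|=\max|x_i|$. In this section all entries of $x$ and $y$ are nonzero
and $(x,1/y)$ is generic. This is almost surely preserved by the steps below.
Put
\[ I(x,y)=\cN(x,1/y)-\#\{y_j<0\}. \]

\begin{lemma}\label{lem:I}
\begin{enumerate}
\item[\rm(a)] $I(x,y)\eqd I(y,x)$.
\item[\rm(b)] Let $p=1/\xi$ be an entry of $x$, let $x'$ consist of the other
entries, and let $y'$ be the $\xi$-corner of $y$. With $m_1=\sum w_jy_j$,
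\begin{equation}\label{eq:step}
 I(x,y)+\one_{\xi<0}\eqd I(x',y')+\one_{\xi<m_1}.
\end{equation}
\item[\rm(c)] If $\xi<0$, $|\xi\eta|<1$, and all $1-\xi x_i$ and $1-\eta y_j$
are positive, then
\[ I\Big(\frac{x-\eta}{1-\xi x},\frac{y-\xi}{1-\eta y}\Big)\eqd I(x,y). \]
\item[\rm(d)] $I(x,y)=0$ if $\|x\|\,\|y\|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from Theorem \ref{thm:recursion} (a) and (b), with
$M(t)=-1/t$ and $M(t)=(t-\eta)/(1-\xi t)$ respectively. For (b), note that
$1/y'$ is the $p$-corner of $1/y$ and that
\begin{equation}\label{eq:indicators}
 \one_{1/t>p}+\one_{t<0}=\one_{t<1/p}+\one_{p<0}.
\end{equation}
By \eqref{eq:recursion} and \eqref{eq:count}, the term to be added to
$I(x',y')$ to obtain $I(x,y)$ is therefore
\[ 1+\#\{y'_j<\xi\}-\#\{y_j<\xi\}-\one_{\xi<0}=\one_{\xi<m_1}-\one_{\xi<0}. \]
In (d) we have $|\xi|>\|y\|$. Then $\|y'\|\le\|y\|$ and the two indicators in
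\eqref{eq:step} agree, so (d) follows by induction.
\end{proof}

Theorem \ref{thm:main} reduces to the following statement.

\begin{proposition}\label{prop:edge}
Let $x,y\in\R^N$ have uniformly bounded entries, and suppose that as
$N\to\infty$
\begin{equation}\label{eq:hyp}
\begin{gathered}
 \av x,\av y=O(N^{-2/3}),\qquad \av{x^2},\av{y^2}=1+o(N^{-1/3}),\\
 \av{x^3}\to\sigma_1,\qquad\av{y^3}\to\sigma_2,\qquad
 \sigma=\sigma_1+\sigma_2>0,\\
 N^{2/3}(\av x+\av y)\to-\sigma^{1/3}\zeta .
\end{gathered}
\end{equation}
Then $I(x,y)\to\cE(\zeta,\infty)$ in law. If $x$ has one exceptional entry
$p$, left out of the bound and of the averages, and
$(\sigma N)^{1/3}/p\to\tau\in\R$, then
$I(x,y)+\one_{p<0}\to\cE(\zeta,\tau)$ in law.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:edge}]
Let $v_1,t_1$ be the second and third central moments of the numbers
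$(\omega_1-a_i)^{-1}$, and let $v_2,t_2$ be those of $(\omega_2-b_i)^{-1}$.
Differentiation gives
\begin{equation}\label{eq:Kprime}
 K'(u)=\frac{v_1v_2-u^4}{u^2(v_1+u^2)(v_2+u^2)},\qquad
 \frac{K''(u)}2=\sum_{k=1}^2\frac{t_k+3uv_k+u^3}{(v_k+u^2)^3}-\frac1{u^3}.
\end{equation}
So $v_1v_2=u^4$, and both $v_k$ are bounded above and below. Substituting
$v_2=u^4/v_1$ we find
\[ \gamma^3=\sigma\vartheta^{-3},\qquad
 \sigma=\frac{t_1}{v_1^{3/2}}+\frac{t_2}{v_2^{3/2}},\qquad
 \vartheta=\frac{v_1+u^2}{\sqrt{v_1}} . \]
We pass to a subsequence along which $u,v_k,t_k$ converge. Let
$\varepsilon_n=\gamma n^{-2/3}\zeta$ and
\[ x_i=\frac1{\sqrt{v_1}}\Big(\frac1{\omega_1+\varepsilon_n-a_i}-u\Big),\qquad
 y_i=\frac1{\sqrt{v_2}}\Big(\frac1{\omega_2-b_i}-u\Big). \]
Then $\av y=0$ and $\av x=-\vartheta\varepsilon_n+O(\varepsilon_n^2)$, and
\eqref{eq:hyp} holds. It still holds after the entries of $a,b$ are moved up,
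or down, by $O(n^{-2})$. By monotonicity we may thus assume genericity.

The map $M(t)=v_1^{-1/2}((\omega_1-t)^{-1}-u)$ sends $a-\varepsilon_n$ to $x$.
Since $E=\omega_1+\omega_2-1/u$, it sends $E-b$ to $1/y$. Theorem
\ref{thm:recursion} (b), together with \eqref{eq:indicators} for
$t=\omega_2-b_i$ and $p=u$, gives
\[ \cN(a,E+\varepsilon_n-b)\eqd n_0+I(x,y). \]
With \eqref{eq:deflambda} this proves (a). In (b) the entry $p$ of $x$ that
comes from $a_*$ satisfies $(\sigma n)^{1/3}/p\to\tau$. It adds the term
$\one_{a_*>\omega_1+\varepsilon_n}=\one_{p<0}$ on the right, and (b) follows.
\end{proof}

The rest of this section proves Proposition \ref{prop:edge}. For weights
$w$ of length $n$ and $m_d=\sum w_jy_j^d$ we have
\begin{equation}\label{eq:dirichlet}
\begin{gathered}
 \E m_d=\av{y^d},\qquad
 \operatorname{Var}m_1=\frac{\av{y^2}-\av y^2}{\beta n/2+1},\\
 \P\big(|m_d-\av{y^d}|>n^{-0.49}\av{y^{2d}}^{1/2}\big)=O(n^{-D})
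 \quad\text{for every }D .
\end{gathered}
\end{equation}
The last bound follows from Rosenthal's inequality, since $w$ is a normalized
vector of independent Gamma variables. In the same way
$\E(m_1-\av y)^4=O(n^{-2})$ if $y$ is bounded.

\subsection{The count in a gap}

\begin{lemma}\label{lem:gap}
Let $x,y\in\R^N$ have uniformly bounded entries, with $\av x,\av y=O(1/N)$ and
$\av{x^2}\av{y^2}\le1-c$ for a fixed $c\in(0,1)$. Then $\P(I(x,y)=0)\to1$.
\end{lemma}

\begin{proof}
We eliminate the entries of $x$ by \eqref{eq:step} in a uniformly random
order. Put $\kappa=c/10$. We go from size $n=N$ down to
$n_*=\lceil N^{\kappa/2}\rceil$, and write $e=(n/N)^\kappa$. Let $\alpha_d$
and $\mu_d$ be the moments of the current vectors $x$ and $y$, and let
$\alpha,\mu$ be the initial second moments. Fix $c'>0$ such that
$\alpha(\mu+c')\le1-c/2$.

We stop as soon as one of the conditions
\begin{equation}\label{eq:stop}
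 |\mu_1|\le n^{-1/3}e^{1/2},\qquad\mu_2\le(\mu+c')e,\qquad\mu_4\le n^{1/10}e^2
\end{equation}
fails. We also stop if $|\alpha_1|$ or $|\alpha_2-\alpha|$ exceeds $n^{-2/5}$,
or, without making the step, if the new weights lie in the exceptional set of
\eqref{eq:dirichlet} for some $d\le3$. These last events have total
probability $o(1)$, by \eqref{eq:dirichlet} and Hoeffding's inequality for
sampling without replacement. Before stopping,
\[ \|y\|\le n^{11/40}e^{1/2},\quad |m_1|\le Cn^{-1/3}e^{1/2},\quad
 m_2=\mu_2+o(e),\quad|m_3|\le Cn^{1/20}e^{3/2}. \]
In particular $|pm_1|<1$, so the two indicators in \eqref{eq:step} agree. If
we reach $n_*$, then $\|y\|^2\le n_*\mu_2=o(1)$ and Lemma \ref{lem:I} (d)
applies. It remains to show that \eqref{eq:stop} fails with probability
$o(1)$.

By \eqref{eq:polar},
\[ \frac{\prod_j(1-ty_j')}{\prod_j(1-ty_j)}=1+\sum_{d\ge1}U_dt^d,\qquad
 U_d=\frac{m_d-pm_{d+1}}{1-pm_1}. \]
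Taking logarithms, we find the increments in one step:
\begin{align*}
 (n-1)\Delta\mu_1&=\mu_1-U_1,\\
 (n-1)\Delta\mu_2&=\mu_2-2U_2+U_1^2,\\
 (n-1)\Delta\mu_4&=\mu_4-4U_4+4U_1U_3+2U_2^2-4U_1^2U_2+U_1^4 .
\end{align*}
Below, expectations are conditional on the past. The entry $p$ is independent
of $w$, and the average of $p/(1-pm_1)$ over $p$ is
$\alpha_1+O(m_1)=O(n^{-1/3})$.

\emph{First moment.} We have $U_1=m_1-p(m_2-m_1^2)/(1-pm_1)$. Thus
\[ |\Delta\mu_1|\le Cn^{-1}e^{1/2},\qquad
 |\E\Delta\mu_1|\le Cn^{-1}\big(e|\mu_1|+n^{-2/5}e^{1/2}\big). \]
The sum $\sum_ne/n$ is bounded. Azuma's inequality and Gronwall's lemma give
$|\mu_1|\le Cn^{-2/5}e^{1/2}$ at all sizes up to the stopping time, with
probability $1-o(1)$.

\emph{Second moment.} Here
\[ (n-1)\E\Delta\mu_2=-\mu_2+\alpha_2\mu_2^2+o(e)\le-\tfrac c3\mu_2+o(e). \]
Since $\kappa<c/3$, the process $\mu_2/e$ has negative drift whenever it
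exceeds $c'/2$. Its increments are $O(n^{-19/20})$, so its martingale part is
uniformly $o(1)$ in probability. Hence it stays below $\mu+c'$ with
probability $1-o(1)$.

\emph{Fourth moment.} Since $|m_5|\le\|y\|m_4$ and $n^{-1/3}\|y\|=o(1)$, we
have $\E U_4=(1+o(1))\mu_4$. From $m_3^2\le m_2m_4$ we get
\[ |U_1|\le C(n^{-1/3}e^{1/2}+e),\quad|U_2|\le C(e+\sqrt{em_4}),\quad
 |U_3|\le C(\sqrt{em_4}+m_4). \]
So the nonlinear terms are at most $(\frac12+Ce)m_4+Ce^2$. For $Z=\mu_4/e^2$
this gives
\[ \E\Delta Z\le\frac{(Ce-1)Z+C}n . \]
Therefore $Z$, killed after the stopping time, has bounded mean. By the
maximal inequality for nonnegative supermartingales, it exceeds $n^{1/10}$ at
some size in $[n,2n]$ with probability $O(n^{-1/10})$. The sum of these
probabilities over dyadic $n\ge n_*$ is $o(1)$.
\end{proof}

\subsection{The alternating chain}

Assume \eqref{eq:hyp}. We call one entry $p=1/\xi$ of $x$ \emph{active}, and
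all other entries of $x$ and $y$ \emph{passive}. Averages now refer to passive
entries. We eliminate $p$ by \eqref{eq:step}. The equation $H(t)=\xi$, with $H$
built from $y$, has $n-2$ solutions between the poles of $H$ and one outside.
The outer solution becomes the active entry. We eliminate it in turn, using
Lemma \ref{lem:I} (a), and this produces a new active entry of $x$. The two
eliminations together form a \emph{round}.

The new passive entries interlace with $y^\circ$, which interlaces with $y$.
So the passive entries stay bounded, and their power sums change by $O(1)$ in
a round. In all steps below the outer solution has the sign of $\xi-m_1$.
Then \eqref{eq:step} says that the law of
\[ J=I(x,y)+\one_{\{\text{the active entry is negative}\}}, \]
as a function of the current state, is a martingale.

We fix a small $\varepsilon>0$, depending on $\sigma$ and on the bound for the
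entries, and put $\delta=\varepsilon^3$. At most $\delta N+O(1)$ rounds are made.
By \eqref{eq:dirichlet} we may assume that $m_1,m_2,m_3$ are always within
$N^{-2/5}$ of their means. In the notation of \eqref{eq:H} put
\[ \kappa_2=\sum_lr_l=m_2-m_1^2,\qquad
 \kappa_3=\sum_lr_ly_l^\circ=m_3-2m_1m_2+m_1^3 . \]

\emph{The start.} If there is an exceptional entry, it is the active one.
Otherwise we may assume $\sigma_2>0$ by symmetry, and we activate the largest
entry $p$ of $x$, which is at least a positive constant. For positive bounded
$p$ we have $\xi>m_1$, so the outer solution $t$ lies to the right of the poles.
Jensen's inequality in \eqref{eq:H} gives
\[ \frac{\kappa_2}{\xi-m_1}+\frac{\kappa_3}{\kappa_2}\le t
 \le\frac{\kappa_2}{\xi-m_1}+\|y\| . \]
Thus $p+\sigma_2-o(1)\le t\le p+C$, and a full round increases $p$ by at least
$\sigma-o(1)$. After a bounded number of rounds $\xi$ lies between a positive
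constant and $\varepsilon/2$, and \eqref{eq:hyp} still holds. We count rounds from
here on.

\emph{One round.} Let $\xi_k$ be the value of $\xi$ after $k$ rounds, and let
$d_k$ be the value of $-\av x-\av y$. Put
\[ v_k=|\xi_k|+N^{-1/3}+\sqrt{k/N},\qquad\varepsilon_k=v_k+o(1), \]
where $o(1)$ is uniform in $k$. Suppose $|\xi_k|\le\varepsilon$. Then
\[ |m_1|+|\kappa_2-1|=O(\varepsilon_kv_k),\qquad
 \kappa_3=\sigma_2+O(\varepsilon_k). \]
The reciprocal $\eta$ of the outer solution satisfies
\begin{equation}\label{eq:expansion}
 \xi=H(1/\eta)=m_1+\kappa_2\eta+\kappa_3\eta^2+O(\eta^3).
\end{equation}
Hence $\eta$ has the sign of $\xi-m_1$, and
\[ \eta=\xi-m_1-\sigma_2\xi^2+O(\varepsilon_kv_k^2),\qquad
 \frac1\eta=\frac{\kappa_2}{\xi-m_1}+\sigma_2+O(\varepsilon_k). \]
By \eqref{eq:H}, the sum of all $n-1$ solutions is
$\sum_jy_j-m_1+\kappa_2/(\xi-m_1)$. So the sum of the passive entries of $y$
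changes by $-\sigma_2+O(\varepsilon_k)$. The second half of the round is the same
with $\sigma_1$. Together,
\begin{align}
 \xi_{k+1}-\xi_k&=d_k-\sigma\xi_k^2+S_{k+1}-S_k+O(\varepsilon_kv_k^2),
 \label{eq:xi}\\
 d_k&=d_0+\frac{\sigma k}N+O\Big(\frac1N\sum_{l<k}\varepsilon_l\Big).
 \label{eq:d}
\end{align}
Here $S_0=0$, and $S_k-S_{k+1}$ is the sum of the two variables $m_1-\E m_1$
of the round. So $S$ is a martingale. Its increments have conditional fourth
moments $O(N^{-2})$, and conditional variances $(4+o(1))/(\beta N)$ for
$k=o(N)$.

By \eqref{eq:xi} and \eqref{eq:d}, $\xi_k$ moves by $O(\varepsilon^2)$ in a round,
and it decreases when $\varepsilon/2\le\xi_k\le\varepsilon$. We stop the chain at the
first $k=k_*$ with $\xi_k\le-\varepsilon/2$. Then $|\xi_k|\le\varepsilon$ up to and
including that time.

\subsection{The diffusion limit}

Put
\[ h=\sigma^{2/3}N^{-1/3},\qquad q_k=\sigma\xi_k/h,\qquad W_k=\sigma S_k/h. \]
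After $k_*$ we continue $W$ with independent Gaussian increments of variance
$4h/\beta$. By the martingale central limit theorem, $W_{\lfloor t/h\rfloor}$
converges in law to $W(t)=2\beta^{-1/2}B_t$. We realize the chains on one
probability space so that the convergence is almost sure and locally uniform.
Let $q$ solve \eqref{eq:riccati}, with $\tau=\infty$ if there is no exceptional
entry, and let $T$ be its first explosion time.

\begin{lemma}\label{lem:diffusion}
Almost surely, $q_{\lfloor t/h\rfloor}\to q(t)$ for $0<t<T$, and $hk_*\to T$.
If $T<\infty$, then $N^{2/3}d_{k_*}\to\sigma^{1/3}(\zeta+T)$.
\end{lemma}

\begin{proof}
The angle $\theta=\arccot(q-W)\in[0,\pi]$ solves
\[ \theta'=\Psi(t,\theta):=(\cos\theta+W(t)\sin\theta)^2-(\zeta+t)\sin^2\theta, \]
and $T$ is the time at which it reaches $\pi$. Let
$\theta_k=\arccot(q_k-W_k)$. Then $\theta_0\to\theta(0)$. For $k<k_*$ and bounded
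$kh$, equations \eqref{eq:xi}, \eqref{eq:d} and Taylor's formula give
\[ \frac{\theta_{k+1}-\theta_k}h=\Psi(kh,\theta_k)
 +O\Big(|\xi_k|+h\sin^2\theta_k\sum_{l<k}|\xi_l|\Big)+o(1), \]
with a deterministic constant in the $O$-term. As $\varepsilon$ is small, the
right-hand side is at least $1/2$ when $\sin\theta_k$ is small enough. So for
small $r$ the chain spends $O(r/h)$ rounds in the region $\sin\theta_k\le r$.
Outside this region $\xi_k=o(1)$. Therefore $h\sum_l|\xi_l|\to0$, where the
sum is over a bounded range of $lh$.

Gronwall's lemma now gives $\theta_k-\theta(kh)\to0$ uniformly. Since
$\Psi=1$ at $\theta=\pi$ and $\theta_{k_*}=\pi-o(1)$, we get $hk_*\to T$. The last
claim follows from \eqref{eq:d}.
\end{proof}

\subsection{Paths that do not explode}

\begin{lemma}\label{lem:zero}
$\liminf\P(J=0)\ge\P(T=\infty)$.
\end{lemma}

\begin{proof}
On $\{T=\infty\}$ we have $q(t)/\sqrt t\to1$ almost surely. For $\tau=\infty$
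see \cite[Section 3]{RRV}. It extends to finite $\tau$ by the Markov property,
since on $\{T>1\}$ the law of $q(1)$ is equivalent to Lebesgue measure for
every $\tau$. Take $t_0$ large, and put $k_0=\lfloor t_0/h\rfloor$ and
$\rho_k=\sqrt{k/N}$. By Lemma \ref{lem:diffusion}, the event
\[ k_*>k_0,\qquad\xi_{k_0}\ge\rho_{k_0}/4 \]
has probability at least $\P(T=\infty)-o(1)$, as $N\to\infty$ and then
$t_0\to\infty$.

We show that on this event $\xi_k$ is likely to remain positive until
$k=\lfloor\delta N\rfloor$. For $k\ge k_0$, equations \eqref{eq:xi} and
\eqref{eq:d} show that $\xi_{k+1}-\xi_k-(S_{k+1}-S_k)$ differs from
$\sigma(\rho_k^2-\xi_k^2)$ by at most $\sigma(\rho_k^2+\xi_k^2)/10$. Hence for
$0\le\xi_k\le\varepsilon$,
\begin{equation}\label{eq:barrier}
 \xi_{k+1}\ge\min\big(\xi_k+\tfrac12\sigma\rho_k^2,\ \tfrac13\rho_k\big)
 +S_{k+1}-S_k .
\end{equation}
Define blocks by $k_{i+1}=k_i+\lceil1/\rho_{k_i}\rceil$, and let
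$c_0=\min(\sigma/4,1/24)$. By Burkholder's inequality for fourth moments, the
oscillation of $S$ on $[k_i,k_{i+1}]$ exceeds $c_0\rho_{k_i}$ with probability
$O(N/k_i^3)$. The sum over all blocks is
$O(N^{1/2}k_0^{-3/2})=O(t_0^{-3/2})$. Outside these events,
\eqref{eq:barrier} shows that $\xi_{k_i}\ge\rho_{k_i}/4$ implies positivity
throughout the block, and
\[ \xi_{k_{i+1}}\ge
 \big(\min(\tfrac14+\tfrac\sigma2,\tfrac13)-c_0\big)\rho_{k_i}
 \ge(\tfrac14+c_0)\rho_{k_i}\ge\tfrac14\rho_{k_{i+1}}. \]

So we reach $k=\lfloor\delta N\rfloor$ with a positive active entry, where
$J=I$, and with $0.9\,\sigma\delta\le d_k\le1.1\,\sigma\delta$. We bring this
state into the form of Lemma \ref{lem:gap}. Let
\[ h_x(\xi)=\Big\langle\frac x{1-\xi x}\Big\rangle\Big/
 \Big\langle\frac1{1-\xi x}\Big\rangle , \]
and define $h_y$ likewise. These are the functions $H(1/\xi)$ for equal
weights. By \eqref{eq:expansion}, for $|\xi|\le2\sqrt\delta$,
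\begin{align*}
 h_y(h_x(\xi))&=\xi-d_k+\sigma\xi^2+O(\delta^{3/2})+o(1),\\
 (h_y\circ h_x)'(\xi)&=1+2\sigma\xi+O(\delta)+o(1).
\end{align*}
Hence $h_y\circ h_x$ has a fixed point $\xi\in(-2\sqrt\delta,-\sqrt\delta/2)$,
at which its derivative is at most $1-\sigma\sqrt\delta/2$. Put $\eta=h_x(\xi)$
and
\[ \tilde x=\frac{x-\eta}{1-\xi x},\qquad\tilde y=\frac{y-\xi}{1-\eta y}. \]
Then $\av{\tilde x}=\av{\tilde y}=0$. The identities
\[ \frac1{1-\xi x}=\frac{1+\xi\tilde x}{1-\xi\eta},\qquad
 \frac x{1-\xi x}=\frac{\eta+\tilde x}{1-\xi\eta} \]
and implicit differentiation give $h_x'(\xi)=\av{\tilde x^2}$. In the same
way $h_y'(\eta)=\av{\tilde y^2}$. Therefore
$\av{\tilde x^2}\av{\tilde y^2}\le1-\sigma\sqrt\delta/2$.

The active entry is positive and $\xi<-\sqrt\delta/2$. So its image is bounded,
and including it changes the averages by $O(1/N)$. If necessary we move $\xi$
and $\eta$ by $O(N^{-2})$ to avoid zero entries. Lemmas \ref{lem:I} (c) and
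\ref{lem:gap} show that $J=0$ in this state with probability $1-o(1)$,
uniformly. We conclude by the martingale property, and let $t_0\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:edge}}

We show by induction on $j\ge0$ that
\begin{equation}\label{eq:liminf}
 \liminf_{N\to\infty}\P(J=j)\ge\P(\cE(\zeta,\tau)=j)
\end{equation}
for every sequence as in the proposition, with any bound on the entries. The
case $j=0$ is Lemma \ref{lem:zero}.

Let $j\ge1$ and consider the event $T<\infty$. At time $k_*$ the active entry
lies in $[-2/\varepsilon,-1/\varepsilon]$, so $J=I+1$. We declare this entry passive.
Since $k_*=O(N^{1/3})$, Lemma \ref{lem:diffusion} shows that the resulting
states almost surely satisfy \eqref{eq:hyp}, with $\zeta+T$ in place of $\zeta$
and with no exceptional entry. The martingale property, the induction
hypothesis and Fatou's lemma give
\[ \liminf_{N\to\infty}\P(J=j)\ge
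 \int_{[0,\infty)}\P(\cE(\zeta+t,\infty)=j-1)\,\P(T\in dt). \]
By the strong Markov property the integral is $\P(\cE(\zeta,\tau)=j)$. This
proves \eqref{eq:liminf}. The right-hand sides of \eqref{eq:liminf} add up to
one, so $J$ converges in law to $\cE(\zeta,\tau)$. Proposition \ref{prop:edge}
and Theorem \ref{thm:main} are proved. \qed

\section{Special cases}

\subsection{The largest eigenvalues}

\begin{corollary}\label{cor:top}
Let $\mu,\nu$ be compactly supported probability measures with right
endpoints $\mu_+,\nu_+$, and suppose that
\begin{equation}\label{eq:topcond}
 \int\frac{d\mu(t)}{(\mu_+-t)^2}=\int\frac{d\nu(t)}{(\nu_+-t)^2}=\infty,
 \qquad\mu(\{\mu_+\})+\nu(\{\nu_+\})<1 .
\end{equation}
Let the empirical measures of $a,b\in\R^n$ converge weakly to $\mu,\nu$, and
let $\max a_i\to\mu_+$ and $\max b_i\to\nu_+$. Then for large $n$ there is a
regular right edge $E_n$ with $n_0=0$. Consequently, for every $\beta>0$,
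\[ \gamma^{-1}n^{2/3}\big(\lambda_1(a,b)-E_n\big)\to\mathrm{TW}_\beta
 \qquad\text{in law.} \]
\end{corollary}

\begin{proof}
Form $K$ from $\mu$ and $\nu$, with the branches $\omega_1>\mu_+$ and
$\omega_2>\nu_+$. It is defined for $0<v<v_*$, where
$v_*=\min(G_\mu(\mu_+),G_\nu(\nu_+))$. Put $F_\mu=1/G_\mu$. By
\eqref{eq:Kprime}, $K'$ is a positive smooth multiple of $R-1$, where
\[ R(v)=(F_\mu'(\omega_1)-1)(F_\nu'(\omega_2)-1). \]
The Nevanlinna representation gives
$F_\mu'(\omega)-1=\int(\omega-t)^{-2}d\rho(t)$, with a nonzero measure $\rho$ on
the convex hull of the support of $\mu$. So $R'>0$, and $R(v)\to0$ as $v\to0$.

If $v_*<\infty$, then $R\to\infty$ as $v\to v_*$, by \eqref{eq:topcond}. If
$v_*=\infty$, then
\[ R\to\big(\mu(\{\mu_+\})^{-1}-1\big)\big(\nu(\{\nu_+\})^{-1}-1\big)
 \in(1,\infty]. \]
In both cases $K'$ has a zero $u\in(0,v_*)$ with $K''(u)>0$. The functions $K$
formed from $a$ and $b$ converge uniformly in a complex neighbourhood of $u$.
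So they have critical points that tend to $u$ and satisfy
\eqref{eq:regular}.
\end{proof}

The integrals in \eqref{eq:topcond} diverge for all finitely supported
measures. They also diverge for every density that vanishes at most linearly
at its right endpoint, such as the semicircle and Marchenko--Pastur densities.

\subsection{Random summands}

Let $a$ and $b$ be independent random vectors. In view of \eqref{eq:law}, the
$j$th eigenvalue of their $\beta$-sum has the law of $\lambda_j(a,b)$ averaged
over $a$ and $b$.

\begin{corollary}
Suppose that the hypotheses of Corollary \ref{cor:top} hold in probability.
Let $E,\gamma,\omega_1,\omega_2$ be computed from $\mu,\nu$. Suppose also that
$G_a-G_\mu$ and $G_b-G_\nu$ are $o(n^{-2/3})$ in probability, uniformly in
complex neighbourhoods of $\omega_1$ and $\omega_2$ respectively. Then
$\gamma^{-1}n^{2/3}(\lambda_1-E)\to\mathrm{TW}_\beta$ in law.
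\end{corollary}

\begin{proof}
The two functions $K$ differ by $o(n^{-2/3})$ near $u$, and so do their
minimum values. Thus $E_n-E=o(n^{-2/3})$ in probability. We apply Corollary
\ref{cor:top} along almost surely convergent subsequences and use dominated
convergence.
\end{proof}

\end{document}
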